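\documentclass{amsart}
\usepackage{amssymb}
\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\TT{\mathbb T}
\newcommand\CI{\mathcal C^\infty}
\newcommand\CIc{\mathcal C_c^\infty}
\newcommand\maA{\mathcal A}
\newcommand\maK{\mathcal K}
\newcommand\maL{\mathcal L}
\newcommand\maM{\mathcal M}
\newcommand\maP{\mathcal P}
\newcommand\maQ{\mathcal Q}
\newcommand\maT{\mathcal T}
\newcommand\HH{\operatorname{HH}}
\newcommand\HC{\operatorname{HC}}
\newcommand\WF{\operatorname{WF}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Ktop{K^{\mathrm{top}}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

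\title[Homology of microlocal operators]
{$K$-theory and homology of algebras of families of microlocal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the algebra of all operators that do not increase wave front
sets, modulo regularizing operators. We prove that its algebraic
$K$-theory, Hochschild homology, and cyclic homology are the homology of
the cosphere bundle with coefficients in the corresponding invariant of
the regularizing operators. In degrees at most one its algebraic
$K$-theory is the topological $K$-theory of the cosphere bundle, also for
families. This classifies, up to stable elementary equivalence, all
systems that are microhypoelliptic together with their adjoints, with no
assumption on the characteristic set or on the loss of derivatives. As an
application, we determine which scalar symbols, and stably which matrix
symbols, are principal symbols of such systems.
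\end{abstract}
\maketitle \tableofcontents

\section*{Introduction}

The residue traces and the index formulas of a pseudodifferential calculus
are governed by the homology of its algebra of complete symbols. For
classical symbols on a closed manifold, this homology was found by
Wodzicki and by Brylinski and Getzler \cite{BG}. Benameur and Nistor
\cite{BN} treated families of operators on the fibers of a fibration
$\pi:M\to B$, with index theory for families as an intended application.
For closed fibers, their answer is given by the cohomology of $V\times S^1$
and of its fibers, where
\[
        V:=S^*_{vert}(M)
\]
is the vertical cosphere bundle. These computations rest on the filtration
by order.

The parametrix of a general hypoelliptic operator lies in no calculus with
such a filtration. The index theory of these operators has therefore been
developed one class at a time: for symbols of type $(\rho,\delta)$
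\cite{Ho1}, on contact and Carnot manifolds \cite{vE,GK}, and for
maximally hypoelliptic operators \cite{Mo}.

In this paper, we study the largest algebra of operators that are
localized on $V$. It consists of all smooth families of operators that do
not increase wave front sets (see Section \ref{Sec.Alg}). We denote by
$\maQ=\maQ(M|B)$ its quotient by the regularizing families. Throughout,
$B$ and the fibers are closed manifolds. When $B$ is a point, a matrix $T$
is invertible over $\maQ$ if, and only if, $T$ and $T^*$ are
\emph{microhypoelliptic}, that is, $\WF(Tu)=\WF(u)=\WF(T^*u)$ for all
distributions $u$.

Let $E$ be algebraic $K$-theory, Hochschild homology, or cyclic homology,
regarded as a spectrum. No topology on the algebras is used. For $B$ a
point, our first result is (Theorem \ref{thm.homology})
\begin{equation}\label{eq.i1}
        E(\maQ)\simeq (S^*M)_+\wedge\Sigma E(\Psi^{-\infty}(M)).
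\end{equation}
Compared with the classical answer, the circle has disappeared, and the
residue trace with it. For any fibration, the principal symbol extends to
isomorphisms from algebraic to topological $K$-theory (Theorem
\ref{thm.K}):
\begin{equation}\label{eq.i2}
        \sigma:K_i(\maQ(M|B))\xrightarrow{\ \sim\ }K^{i}(V),
        \qquad i\le 1.
\end{equation}
Thus a system that is microhypoelliptic together with its adjoint becomes
a classical elliptic system after stabilization and finitely many row
operations with microlocal entries. Its class in $K^1(V)$ is the only
invariant of this equivalence, and the index theorem for families holds
for it (Theorem \ref{thm.reduction}).

The isomorphism \eqref{eq.i2} is local on $V$, and this allows us to decide
when a degenerate principal symbol can be made hypoelliptic by a
perturbation. Let $a$ be a smooth matrix function on $S^*M$, with arbitrary
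characteristic set $C=\{\det a=0\}$. If $a$ is the principal symbol of a
system that is microhypoelliptic together with its adjoint, then
\begin{equation}\label{eq.i3}
        [a]\in K^1(S^*M\smallsetminus C)\ \text{ extends to }S^*M .
\end{equation}
No lower order terms can remove this obstruction. The condition is also
sufficient for scalar symbols, and for matrix symbols after a
stabilization that does not change $C$ (Theorem \ref{thm.symbols}).

The model for \eqref{eq.i1} is Paschke duality \cite{Pa,Hi}, especially in
the sheaf theoretic form of Roe and Siegel \cite{RS}. It identifies
$K$-homology \cite{At,BDF} with the topological $K$-theory of a
$C^*$-algebra of pseudolocal operators. It does not apply to $\maQ$, whose
elements are unbounded and have no functional calculus. We use instead the
Eilenberg swindle of controlled algebra \cite{PW,ACFP}, carried out with
wave packets in the spirit of \cite{CF}. Excision was applied to the
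classical symbol map by Suslin and Wodzicki \cite{SW}. Cohomological index
classes defined without symbols appear in \cite{MW}. For symplectic
characteristic manifolds, the obstruction given by the index of a model
operator is familiar from \cite{Sj,BdM}.

Our results have some limits. We do not compute the coefficient groups in
\eqref{eq.i1} in positive degrees, and we do not treat corners. We give no
algorithm for $\sigma(T)$. The perturbations that prove the sufficiency of
\eqref{eq.i3} are compact pseudodifferential operators, but need not have
negative order.

The paper is organized as follows. Section \ref{Sec.Exc} collects the
homological tools. Section \ref{Sec.Alg} introduces the algebras, and
Section \ref{Sec.WP} represents their elements by matrices. Section
\ref{Sec.Hom} contains the swindle and the proofs of \eqref{eq.i1} and
\eqref{eq.i2}. Section \ref{Sec.Rel} localizes to compact subsets of $V$.
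The applications are in Section \ref{Sec.Ex}.

\section{Excision and regularizing operators\label{Sec.Exc}}

Algebras are complex and need not have a unit. The letter $E$ stands for
non-connective algebraic $K$-theory $K$, Hochschild homology $\HH$, or
cyclic homology $\HC$, as a functor to spectra, and $E_i=\pi_iE$. Colimits
of spectra are homotopy colimits. We call an algebra \emph{$H$-unital} if
its $b'$-complex is acyclic, both over $\mathbb Q$ and over $\CC$. We shall
use the following facts \cite{Wo,SW,Co}.
\begin{enumerate}
\item[(E1)] $E$ commutes with directed unions.
\item[(E2)] If $I$ is an $H$-unital ideal of $A$, then
$E(I)\to E(A)\to E(A/I)$ is a fiber sequence. If $A/I$ is also $H$-unital,
so is $A$.
\item[(E3)] Let $I$ be $H$-unital. The two corner embeddings $I\to M_2(I)$
induce the same isomorphism on $E_*$. If $\alpha,\beta:I\to J$ are
morphisms whose images annihilate each other, then
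$E_*(\alpha+\beta)=E_*(\alpha)+E_*(\beta)$.
\item[(E4)] An algebra with local units is $H$-unital. So is an algebra in
which any finitely many elements can be written $x_i=y_icd$, where $c$ and
$cd$ have the same left annihilator.
\end{enumerate}

\begin{lemma}\label{lem.inner}
Let $\alpha:I\to J$ be a morphism of $H$-unital algebras, with $J$ a
subalgebra of a unital algebra $\Lambda$. Let $v,w\in\Lambda$ satisfy
\[
 v\alpha(x),\ \alpha(x)w,\ v\alpha(x)w\in J,\qquad
 \alpha(x)wv\alpha(y)=\alpha(xy)
\]
for all $x,y\in I$. Then $\alpha$ and $v\alpha w$ induce the same map on
$E_*$.
\end{lemma}

\begin{proof}
The map $(x_{ij})\mapsto\operatorname{diag}(1,v)(\alpha(x_{ij}))
\operatorname{diag}(1,w)$ is a morphism $M_2(I)\to M_2(J)$. It restricts to
$\alpha$ and $v\alpha w$ on the two corners. Apply (E3).
\end{proof}

A functor $G$ from the open subsets of a manifold to spectra is a
\emph{cosheaf} if $G(\emptyset)=0$, if it takes Mayer--Vietoris squares to
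pushouts, and if it takes directed unions to colimits.

\begin{lemma}\label{lem.basis}
If $G$ is a cosheaf and $\mathcal B$ is a basis of the topology, then
$G(W)\simeq\colim_{U\in\mathcal B,\,U\subset W}G(U)$ for every open set $W$.
\end{lemma}

\begin{proof}
A cosheaf extends to a colimit preserving functor on sheaves of spaces. On
a manifold, equivalences of such sheaves are detected on stalks
\cite[\S7.2]{Lu}. The stalk of $\colim U$ at $x\in W$ is the nerve of the
poset $\{U\in\mathcal B: x\in U\subset W\}$. This poset is cofiltered, so
its nerve is contractible.
\end{proof}

Let $\maK$ be the algebra of rapidly decreasing infinite matrices. An
eigenbasis of the Laplacian identifies it with the regularizing operators
on any closed manifold of positive dimension. For a manifold $Y$, put
$J_Y=\CIc(Y,\maK)$, and let $\bar J_Y$ be its $C^*$-completion. The algebra
$J_Y$ is $H$-unital. Indeed, in (E4) take $c=d=\chi\Delta$, where
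$\chi\in\CIc(Y)$ equals $1$ on the supports of the $x_i$, and where
$\Delta\in\maK$ is a positive diagonal matrix decreasing so slowly that
$x_i\Delta^{-2}\in J_Y$.

For $C^*$-algebras there is a natural map of spectra $K\to\Ktop$
\cite{Ro}. The next result goes back to Tapia \cite{Ta}. We include a proof
of the form that we need.

\begin{proposition}\label{prop.neg}
The map $c_i:K_i(J_Y)\to\Ktop_i(\bar J_Y)$ is bijective for $i\le0$ and
surjective for $i=1$. Equivalently, the fiber of $K(J_Y)\to\Ktop(\bar J_Y)$
has no homotopy in degrees $\le0$.
\end{proposition}

\begin{proof}
The cases $i=0,1$ hold because $J_Y$ is dense in $\bar J_Y$ and stable
under holomorphic functional calculus. Let $i<0$, and assume that $c_{i+1}$
is bijective for all $Y$. Let $\maT$ be the smooth Toeplitz algebra, with
shift $S$ and $e=1-SS^*$. Consider the extension
\[
 0\to J':=\CIc(Y,\maK\widehat\otimes\maK)\to
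 J'':=\CIc(Y,\maK\widehat\otimes\maT)\to J_{Y\times S^1}\to0 .
\]
Under $\maK\widehat\otimes\maK\simeq\maK$, the map $x\mapsto x\otimes e$
from $J_Y$ to $J'$ is conjugation by an isometry. By Lemma \ref{lem.inner}
it is an isomorphism on $K_*$, and the same is true for $\Ktop_*$. In $J''$
we have $x\otimes1=x\otimes e+x\otimes SS^*$, and the second summand induces
the same map as $x\otimes1$. Hence $K_*(J')\to K_*(J'')$ is zero, so the
boundary map is onto. It kills the functions that are constant on $S^1$,
because they lift. We obtain a surjection
\[
        K_{i+1}(J_{Y\times S^1})/K_{i+1}(J_Y)\to K_i(J').
\]
Its composite with the comparison map is bijective, by the induction
hypothesis and Bott periodicity. So both maps are bijective.
\end{proof}

\section{Algebras of microlocal operators\label{Sec.Alg}}

Let $\pi:M\to B$ be a fibration over a closed manifold, with closed fiber
$F$ of dimension $n\ge1$. We also write $\pi$ for the projection $V\to B$.
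Let $\Psi^0$ and $\Psi^{-\infty}$ be the smooth families of classical
operators of order zero and of regularizing operators. For $A\in\Psi^0$,
the set $\WF(A)\subset V$ is its microsupport.

Let $\maL$ be the algebra of continuous $\CI(B)$-linear operators on
$\CI(M)$ that have a fiberwise formal adjoint of the same kind. It does not
depend on the choice of fiber densities. In a local trivialization,
$T\in\maL$ is a family $(T_b)$ with the following property. For every $s$
there is an $s'$ such that the $b$-derivatives of order $\le s$ of $T_b$
and $T_b^*$ are bounded from $H^{s'}(F)$ to $H^s(F)$, locally uniformly in
$b$. In particular, each $T_b$ acts on distributions, and $\Psi^{-\infty}$
is an ideal of $\maL$.

\begin{definition}
A family $T\in\maL$ is \emph{microlocal} if $ATA'\in\Psi^{-\infty}$
whenever $A,A'\in\Psi^0$ have disjoint microsupports. We denote by $\maM$
the set of microlocal families and put $\maQ=\maM/\Psi^{-\infty}$.
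\end{definition}

Inserting a microlocal partition of unity between two factors shows that
$\maM$ is an algebra. It contains the operators of any order and of type
$(\rho,\delta)$ with $\rho>0$ and $\delta<1$, and hence the Heisenberg
operators. For $T\in\maM$, let $\WF(T)\subset V$ be the smallest closed set
such that $AT$ is regularizing whenever $\WF(A)$ is disjoint from it. Then
$TA$ is also regularizing for these $A$. The same device gives
$\WF(TT')\subset\WF(T)\cap\WF(T')$, and shows that $\WF(T)=\emptyset$ only
for $T\in\Psi^{-\infty}$.

The following statement holds equally for operators between sections of
vector bundles. It is the microlocal version of a classical argument
\cite[Chapter 52]{Tr}.

\begin{proposition}\label{prop.hypo}
Let $B$ be a point. An operator $T\in\maL$ is microlocal if, and only if,
$\WF(Tu)\subset\WF(u)$ for all distributions $u$. A microlocal $T$ is
invertible in $\maQ$ if, and only if, $T$ and $T^*$ are microhypoelliptic.
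\end{proposition}

\begin{proof}
If $T$ does not increase wave front sets, then $ATA'$ maps distributions to
smooth functions. It is then regularizing by the closed graph theorem. The
converse is clear, and so is the microhypoellipticity of invertible
elements.

Suppose that $T$ and $T^*$ are microhypoelliptic. The Fr\'echet space
$\{u\in L^2:Tu\in\CI\}$ coincides with $\CI(M)$. By the open mapping
theorem, for each $s$ there is an $s'$ with
$\|u\|_s\le C(\|Tu\|_{s'}+\|u\|_0)$. Thus $T$ has finite dimensional kernel
and closed range in $\CI(M)$. The same holds for $T^*$, and the
distributional kernels of both are smooth. The generalized inverses of $T$
and $T^*$ are therefore continuous on $\CI(M)$ and adjoint to each other.
So the generalized inverse $R$ of $T$ lies in $\maL$, and $1-RT$ and $1-TR$
are regularizing. Finally, $\WF(Ru)=\WF(TRu)=\WF(u)$.
\end{proof}

For open sets $Y\subset B$ and $U\subset V$, we use the following ideals.
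\begin{itemize}
\item $\maK(Y)$ consists of the regularizing families with compact support
in $Y$.
\item $\maM(U)$ consists of the $T\in\maM$ that have $\WF(T)\subset U$ and
compact support in $\pi U$.
\item $\maQ(U)$ consists of the $T\in\maQ$ with $\WF(T)\subset U$.
\end{itemize}
They form exact sequences, natural in $U$,
\begin{equation}\label{eq.ext}
        0\to\maK(\pi U)\to\maM(U)\to\maQ(U)\to0 .
\end{equation}

\begin{lemma}\label{lem.cosheaf}
The functor $U\mapsto E(\maQ(U))$ is a cosheaf on $V$. If $M$ is trivial
over $\pi U$, then the three algebras in \eqref{eq.ext} are $H$-unital.
\end{lemma}

\begin{proof}
Classical operators with microsupport in $U$ provide local units for
$\maQ(U)$. A microlocal partition of unity gives
$\maQ(U\cup U')=\maQ(U)+\maQ(U')$, and
$\maQ(U\cap U')=\maQ(U)\cap\maQ(U')$. So (E2) gives the Mayer--Vietoris
property. Microsupports are compact, so (E1) applies to directed unions.
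For the last assertion, use $\maK(\pi U)\simeq J_{\pi U}$ and (E2).
\end{proof}

\section{Wave packets\label{Sec.WP}}

Fix a smooth density on $F$ and a distance $d$ on $X=S^*F$. By a
\emph{chart} we mean a measure preserving embedding of an open subset of
$F$ into $\TT^n=\RR^n/\ZZ^n$. Charts cover $F$. We write $\|\cdot\|_s$ for
the Sobolev norms and $f\otimes\bar g$ for the operator
$u\mapsto\la u,g\ra f$.

\begin{definition}
A \emph{packet family} is a countable family of functions $f_i\in\CI(F)$,
with weights $w_i\ge16$ and positions $c_i\in X$. We require that
$\sum w_i^{-N}<\infty$ for some $N$, and the following.
\begin{enumerate}
\item[(P1)] There is $\kappa\ge1$ such that $\|f_i\|_s\le C_sw_i^{\kappa s}$
and $\|f_i\|_{-s}\le C_sw_i^{-s/\kappa}$ for all $s\ge0$.
\item[(P2)] If $A\in\Psi^0(F)$ and $\epsilon>0$, then
$\|Af_i\|_s\le C_sw_i^{-s}$ for all $s\ge0$ and all $i$ with
$d(c_i,\WF(A))\ge\epsilon$.
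\end{enumerate}
\end{definition}

\begin{lemma}\label{lem.packets}
(a) There is a packet family $(f_\gamma)_{\gamma\in\Gamma}$ with
$\sum f_\gamma\otimes\bar f_\gamma=1$.

(b) Let weights $w_i\ge16$ with $\sum w_i^{-N}<\infty$ be given, together
with positions $c_i$ in a compact subset of $X$ lying over a chart. Then
there is an orthonormal packet family with these weights and positions.
\end{lemma}

\begin{proof}
We begin on $\TT^n$. Choose a real $\psi\in\CIc(\RR^n)$ with
$\sum_{\alpha\in\ZZ^n}\psi(\xi-\alpha)^2=1$, and put
$\psi_\alpha(\xi)=\psi(\la\xi\ra^{-1/2}\xi-\alpha)$. The support of
$\psi_\alpha$ has diameter $O(\la\alpha\ra)$. On it,
$\la\xi\ra\asymp\la\alpha\ra^2$, the angle between $\xi$ and $\alpha$ is
$O(\la\alpha\ra^{-1})$, and
$|\partial^\beta\psi_\alpha|\le C_\beta\la\alpha\ra^{-|\beta|}$. Choose
integers $L_\alpha\asymp\la\alpha\ra$ exceeding this diameter. For
$y\in\TT^n$, set
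\[
 \varphi_{\alpha,y}(x)=L_\alpha^{-n/2}\sum_{k\in\ZZ^n}
 \psi_\alpha(k)e^{2\pi ik\cdot(x-y)} .
\]
Then $\|\varphi_{\alpha,y}\|_s\le C_s\la\alpha\ra^{2s}$ for all real $s$,
and $\|\varphi_{\alpha,y}\|_0\asymp1$ for large $\alpha$.

Let $A$ have full symbol $a(x,k)$, and suppose that $(y,\alpha/|\alpha|)$
stays at distance at least $\epsilon$ from $\WF(A)$. The function
$A\varphi_{\alpha,y}$ is given by the same sum with the factor $a(x,k)$
inserted. For $x$ close to $y$, this factor is $O(\la\alpha\ra^{-\infty})$
on the support of $\psi_\alpha$. For the other $x$, each summation by parts
in $k$ gains a factor $\la\alpha\ra^{-1}$. The same applies to derivatives,
so
\begin{equation}\label{eq.decay}
        A\varphi_{\alpha,y}=O(\la\alpha\ra^{-\infty})
        \quad\text{in }\CI(\TT^n).
\end{equation}

(a) Let $y$ run over $L_\alpha^{-1}\ZZ^n/\ZZ^n$. By orthogonality of
characters, the sum of the $\varphi_{\alpha,y}\otimes\bar\varphi_{\alpha,y}$
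over $y$ is the Fourier multiplier $\psi_\alpha^2$. The sum over all
$(\alpha,y)$ is thus the identity. Choose finitely many real functions
$\chi$ on $F$, each compactly supported in a chart, with $\sum\chi^2=1$.
Take the functions $\chi\varphi_{\alpha,y}$, with weights $16\la\alpha\ra$.
The position is $(y,\alpha/|\alpha|)$ if $\alpha\ne0$ and $y$ lies in a
fixed compact neighborhood of $\operatorname{supp}\chi$ in the chart. It is
arbitrary otherwise. Then (P1) is clear and (P2) follows from
\eqref{eq.decay}.

(b) Number the indices $i=1,2,\dots$ so that $w_i$ is nondecreasing. Then
$i\le Cw_i^N$. The integers $r_i=i+\lfloor w_i\rfloor$ are strictly
increasing, and $w_i\le r_i\le Cw_i^{N+1}$. Write $c_i=(y_i,\theta_i)$ in
the chart, with $|\theta_i|=1$. Let $\alpha_i$ be a lattice point nearest
to $Rr_i\theta_i$, where $R$ is a large constant. The $\psi_{\alpha_i}$
have disjoint supports, so the normalizations $h_i$ of the
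$\varphi_{\alpha_i,y_i}$ are orthonormal.

Let $\chi$ be real, compactly supported in the chart, and equal to $1$ near
the closure of $\{y_i\}$. The $\chi h_i$ form a packet family with the
given weights and positions. Their Gram matrix is $1+G$. By
\eqref{eq.decay},
$|G_{ij}|\le C_s(\la\alpha_i\ra\la\alpha_j\ra)^{-s}$ for all $s$, with
$C_s$ independent of $R$. So $\|G\|<1/2$ for large $R$. The matrix
$(1+G)^{-1/2}-1$ has the form $-G/2+GG'G$ with $G'$ bounded, hence it is
rapidly decreasing. Orthonormalizing by $(1+G)^{-1/2}$ changes $\chi h_i$
by $O(w_i^{-\infty})$ in $\CI(F)$. This preserves (P1) and (P2).
\end{proof}

Let $Y$ be a manifold of parameters, and let $(f_i)$ and $(f'_j)$ be packet
families. We consider matrices $(t_{ij})$ whose entries are smooth
functions on $Y$ with a common compact support. Let $|\cdot|_s$ be the
$C^s$-norm on that support. The matrix is \emph{tempered} if for every $s$
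there are $m$ and $C$ with
\begin{equation}\label{eq.temp}
 |t_{ij}|_s\le Cw_i^{-s}(w'_j)^m
 \quad\text{and}\quad |t_{ij}|_s\le Cw_i^m(w'_j)^{-s}.
\end{equation}
It is \emph{negligible} on a set of pairs $(i,j)$ if
$|t_{ij}|_s\le C_s(w_iw'_j)^{-s}$ on that set, for all $s$.

Let $Z\subset X$ be compact. The matrix is \emph{carried by $Z$} if it is
tempered and, for every $\epsilon>0$, negligible on the pairs with
$d(c_i,c'_j)\ge\epsilon$ or $d(c_i,Z)\ge\epsilon$. A family $T\in\maL$ on
$Y\times F$, compactly supported in $Y$, is \emph{carried by $Z$} if $ATA'$
is regularizing for all $A,A'\in\Psi^0(F)$ with
$\WF(A)\cap\WF(A')\cap Z=\emptyset$. Partitions of unity on $Y$ and on $X$
show that this holds exactly when $T$ is microlocal and
$\WF(T)\subset Y\times Z$.

\begin{lemma}\label{lem.matrix}
(a) If $T$ is carried by $Z$, so is the matrix $\la Tf'_j,f_i\ra$.

(b) If $(t_{ij})$ is carried by $Z$, so is the operator
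$\sum t_{ij}f_i\otimes\bar f'_j$.
\end{lemma}

\begin{proof}
All the estimates below hold also for derivatives in $Y$.

(a) We have $|\la Tf'_j,f_i\ra|\le C\|f'_j\|_{s'}\|f_i\|_{-s}$, and
similarly with $T^*$. So the matrix is tempered by (P1). Cover the compact
set of $(c,c')$ with $d(c,c')\ge\epsilon$ or $d(c,Z)\ge\epsilon$ by
finitely many products $Z_1\times Z_2$ of compact sets with
$Z_1\cap Z_2\cap Z=\emptyset$. For each product, choose $A$ and $A'$
microlocally equal to $1$ near $Z_1$ and $Z_2$, such that $A^*TA'$ is
regularizing. For $c_i\in Z_1$ and $c'_j\in Z_2$, (P2) gives
$f_i=Af_i+O(w_i^{-\infty})$ and $f'_j=A'f'_j+O((w'_j)^{-\infty})$ in
$\CI(F)$. The main term $\la A^*TA'f'_j,f_i\ra$ is negligible by the
negative norm estimates in (P1). So are the error terms, because $T$ and
$T^*$ are continuous on $\CI(F)$.

(b) By (P1), the coefficients $\la u,f'_j\ra$ of a smooth function decrease
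rapidly. Tempered matrices preserve rapid decrease, and rapidly decreasing
combinations of the $f_i$ are smooth. The same holds for the adjoint, so
the operator $T$ in question lies in $\maL$. Let
$\WF(A)\cap\WF(A')\cap Z=\emptyset$. The kernel of $ATA'$ is
$\sum t_{ij}\,Af_i\otimes\overline{A'^*f'_j}$. By compactness, there is
$\epsilon>0$ such that each pair $(i,j)$ satisfies one of
\[
 d(c_i,\WF(A))\ge\epsilon,\quad d(c'_j,\WF(A'))\ge\epsilon,\quad
 d(c_i,c'_j)\ge\epsilon,\quad d(c_i,Z)\ge\epsilon .
\]
In the first two cases, (P1), (P2), and \eqref{eq.temp} show that the
corresponding term is $O((w_iw'_j)^{-\infty})$ in $\CI$. In the last two,
this follows from (P1) and the negligibility of $t_{ij}$. The kernel is
therefore smooth.
\end{proof}

\section{Homology and $K$-theory of families\label{Sec.Hom}}

A \emph{box} is an open subset of $V$ that has the form $Y\times D$ in a
trivialization of $M$ over an open set $Y\subset B$, where $D\subset X$
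lies over a chart and is homeomorphic to $\RR^{2n-1}$. Boxes form a basis
of the topology of $V$. The next proposition is the main step of the paper.

\begin{proposition}\label{prop.swindle}
If $U$ is a box, then $E_*(\maM(U))=0$.
\end{proposition}

\begin{proof}
Write $U=Y\times D$ and identify $D$ with $\RR^{2n-1}$. By (E1) and
rescaling, it suffices to show that the inclusion
\[
        \iota:I:=\maM(Y\times\{|z|<1\})\to\maM(U)
\]
is zero on $E_*$. Let $Z=\{|z|\le2\}$. On $Z$, the distance $d$ and the
Euclidean distance are uniformly equivalent.

Take $(f_\gamma)$ as in Lemma \ref{lem.packets}(a). Put
$\tilde c_\gamma=c_\gamma$ if $c_\gamma\in Z$, and $\tilde c_\gamma=0$
otherwise. Let $\ell_\gamma=\log\log w_\gamma$, so that
$1\le\ell_\gamma\le w_\gamma$. For $j=0,1,2,\dots$, define
\[
 \tau_{\gamma j}=\max(0,1-j/\ell_\gamma),\qquad
 c_{\gamma j}=\tau_{\gamma j}\tilde c_\gamma,\qquad
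 w_{\gamma j}=w_\gamma+j .
\]
Let $(g_{\gamma j})$ be an orthonormal packet family with these weights and
positions, given by Lemma \ref{lem.packets}(b). For $T\in I$, put
$t_{\gamma\gamma'}=\la Tf_{\gamma'},f_\gamma\ra$. This matrix depends
multiplicatively on $T$, since $\sum f_\gamma\otimes\bar f_\gamma=1$. It is
carried by $\{|z|\le1\}$. In particular, it is negligible on the pairs with
$c_\gamma\notin Z$ or $c_{\gamma'}\notin Z$. It is thus still carried by
$Z$ when $c$ is replaced by $\tilde c$ in either index, or in both.

Define
\[
 \Phi_j(T)=\sum_{\gamma,\gamma'}t_{\gamma\gamma'}\,
 g_{\gamma j}\otimes\bar g_{\gamma'j},\qquad
 \Phi=\sum_{j\ge0}\Phi_j,\qquad \Phi'=\sum_{j\ge1}\Phi_j .
\]
We claim that $\Phi$ and $\Phi'$ take values in $\maM(U)$. By Lemma
\ref{lem.matrix}(b), it is enough to show that the matrix
$\delta_{jj'}t_{\gamma\gamma'}$ is carried by $Z$. It is tempered, because
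$w_{\gamma j}\le w_\gamma w_{\gamma'j}$. All positions lie in $Z$. So we
must prove negligibility where $|c_{\gamma j}-c_{\gamma'j}|\ge\epsilon$. By
symmetry, assume $w_{\gamma'}\le w_\gamma$. The two positions are not both
zero, so $j\le\ell_\gamma\le w_\gamma$. It therefore suffices to prove
$|t_{\gamma\gamma'}|_s=O(w_\gamma^{-\infty})$. This is known if
$|\tilde c_\gamma-\tilde c_{\gamma'}|\ge\epsilon/2$. Otherwise,
\[
 \epsilon/4\le|\tau_{\gamma j}-\tau_{\gamma'j}|
 \le1-\ell_{\gamma'}/\ell_\gamma ,
\]
which gives $\log w_{\gamma'}\le(\log w_\gamma)^{1-\epsilon/4}$. Then
$w_{\gamma'}^m\le C_mw_\gamma$ for every $m$. The first estimate in
\eqref{eq.temp} yields $|t_{\gamma\gamma'}|_s\le C_sw_\gamma^{1-s}$ for
every $s$, and the claim follows.

By orthonormality, $\Phi$, $\Phi'$, and $\Phi_0$ are morphisms, and the
images of the last two annihilate each other. So
$E_*(\Phi)=E_*(\Phi_0)+E_*(\Phi')$.

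Next let $v=\sum g_{\gamma0}\otimes\bar f_\gamma$. It lies in $\maL$, and
$v^*v=1$. The operators $vT$, $Tv^*$, and $vTv^*=\Phi_0(T)$ are all given
by the matrix $t$, with respect to the families $(f_\gamma)$ or
$(g_{\gamma0})$. They belong to $\maM(U)$ by Lemma \ref{lem.matrix}(b).
Lemma \ref{lem.inner} gives $E_*(\Phi_0)=E_*(\iota)$.

Finally, let $S=\sum g_{\gamma,j+1}\otimes\bar g_{\gamma j}$. Its matrix is
tempered. The displacement $|c_{\gamma,j+1}-c_{\gamma j}|$ is at most
$2/\ell_\gamma$, and it vanishes for $j\ge\ell_\gamma$. It exceeds a given
$\epsilon$ only finitely often, so $S$ is microlocal. We have
$S^*S\Phi=\Phi$ and $S\Phi S^*=\Phi'$. Hence $E_*(\Phi')=E_*(\Phi)$ by
Lemma \ref{lem.inner}. Combining the three identities gives
$E_*(\iota)=0$.
\end{proof}

\begin{theorem}\label{thm.homology}
The boundary maps of \eqref{eq.ext} induce an equivalence
\[
        E(\maQ(M|B))\simeq\colim_{U\ \mathrm{box}}\Sigma E(\maK(\pi U)).
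\]
If $M=B\times F$, then
\[
        E(\maQ(M|B))\simeq(S^*F)_+\wedge\Sigma E(\CI(B,\maK)).
\]
\end{theorem}

\begin{proof}
For a box $U$, Proposition \ref{prop.swindle} shows that the boundary map
$E(\maQ(U))\to\Sigma E(\maK(\pi U))$ is an equivalence. The first formula
follows from Lemmas \ref{lem.basis} and \ref{lem.cosheaf}. For the second,
apply these lemmas to the cosheaf $D\mapsto E(\maQ(B\times D))$ on $S^*F$.
On the sets $D$ occurring in boxes, this cosheaf is equivalent to the
constant functor $\Sigma E(\CI(B,\maK))$. These sets are contractible, so
the same holds for the cosheaf $D\mapsto D_+\wedge\Sigma E(\CI(B,\maK))$.
\end{proof}

\begin{corollary}
If $B$ is a point, then
\[
 \HH_m(\maQ)\simeq\bigoplus_{i+j=m-1}H_i(S^*M;\CC)\otimes\HH_j(\maK),
\]
and likewise for cyclic homology. In particular, $\maQ$ has no nonzero
trace, and $\HH_1(\maQ)\simeq H_0(S^*M;\CC)$.
\end{corollary}

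\begin{proof}
The spectra $\HH(\maK)$ and $\HC(\maK)$ are complexes of vector spaces, and
$\HH_0(\maK)=\CC$ by \cite{Gu}.
\end{proof}

We now bring in the principal symbol. Let $\bar\Psi^0$ be the closure of
$\Psi^0$ in the supremum of the fiberwise $L^2$ operator norms. Put
\[
 \maP(U)=\maM(U)\cap\bar\Psi^0,\qquad
 \maA(U)=\maP(U)/\maK(\pi U)\subset\maQ(U),\qquad \maA=\maA(V).
\]
The principal symbol is a morphism $\maA(U)\to C_0(U)$. The proof of Lemma
\ref{lem.cosheaf} shows that $U\mapsto K(\maA(U))$ is a cosheaf.

\begin{theorem}\label{thm.K}
There are maps $\sigma:K(\maQ(W))\to\Ktop(C_0(W))$, natural in the open set
$W\subset V$, with the following properties.
\begin{enumerate}
\item The composite with $K(\maA(W))\to K(\maQ(W))$ is the map induced by
the principal symbol, naturally in $W$.
\item The fiber of $\sigma$ has no homotopy in degrees $\le1$.
\end{enumerate}
In particular, $K_i(\maQ(M|B))\simeq K^i(V)$ for all $i\le1$.
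\end{theorem}

\begin{proof}
Let $\bar\maP(U)$ consist of the elements of $\bar\Psi^0$ that vanish over
$B\smallsetminus\pi U$ and whose principal symbol vanishes outside $U$. We
have an extension of $C^*$-algebras
\begin{equation}\label{eq.Cstar}
        0\to\bar\maK(\pi U)\to\bar\maP(U)\to C_0(U)\to0 ,
\end{equation}
where $\bar\maK(\pi U)$ is the closure of $\maK(\pi U)$. The extension
$0\to\maK(\pi U)\to\maP(U)\to\maA(U)\to0$ maps to both \eqref{eq.ext} and
\eqref{eq.Cstar}. For a box $U$, we obtain a commutative diagram, natural
in $U$:
\[
\begin{array}{ccccc}
 K(\maQ(U))&\longleftarrow&K(\maA(U))&\longrightarrow&\Ktop(C_0(U))\\
 \big\downarrow&&\big\downarrow&&\big\downarrow\\
 \Sigma K(\maK(\pi U))&=&\Sigma K(\maK(\pi U))&
 \xrightarrow{\ \Sigma c\ }&\Sigma\Ktop(\bar\maK(\pi U)).
\end{array}
\]
The left vertical map is an equivalence by Proposition \ref{prop.swindle}.

The right vertical map is also an equivalence. For $U=Y\times D$, the
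extension \eqref{eq.Cstar} is the tensor product of $C_0(Y)$ with the
extension for $D$ alone. By the K\"unneth theorem, we may assume that $Y$
is a point. Then $\Ktop_0(C_0(D))=0$ and $\Ktop_1(C_0(D))=\ZZ$. A generator
of the latter group gives the Bott class of the open ball
$D\times(0,\infty)\subset T^*F$, whose index is $\pm1$ \cite{AS}.

Take the colimit of the diagram over the boxes in $W$. By Lemma
\ref{lem.basis}, the top row becomes the same row with $W$ in place of $U$.
Define $\sigma$ by going down on the left, along the bottom row, and up on
the right. Then (1) holds by commutativity. The fiber of $\sigma$ is the
colimit of the fibers of the maps $\Sigma c$. These have no homotopy in
degrees $\le1$, by Proposition \ref{prop.neg}, and colimits preserve this
property.
\end{proof}

\section{The relative case\label{Sec.Rel}}

For a compact set $Z\subset V$, let
\[
 \maQ[Z]=\maQ/\maQ(V\smallsetminus Z),\qquad
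 \maA[Z]=\maA/\maA(V\smallsetminus Z).
\]
These are algebras of germs along $Z$. A matrix is invertible over
$\maQ[Z]$ when it has a two-sided microlocal parametrix near $Z$.

\begin{theorem}\label{thm.rel}
There are maps $\sigma:K(\maQ[Z])\to\Ktop(C(Z))$, natural under
restriction, that extend the principal symbol on $\maA[Z]$. They induce
isomorphisms $K_i(\maQ[Z])\simeq K^i(Z)$ for $i\le1$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm.K} to $V\smallsetminus Z\subset V$, take cofibers,
and use (E2).
\end{proof}

In the rest of this section $B$ is a point. Let $a$ be a smooth function on
$V=S^*M$ with values in $M_N(\CC)$, and let $C=\{\det a=0\}$.

\begin{definition}\label{def.principal}
An operator $T$ \emph{has principal symbol $a$} if it is a matrix of
pseudodifferential operators of order $0$ and type $(\rho,1-\rho)$, for
some $\rho>1/2$, whose local complete symbols are $a(x,\xi/|\xi|)+o(1)$ as
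$|\xi|\to\infty$.
\end{definition}

This includes classical operators with arbitrary lower order terms.
Operators of other orders are reduced to order zero by a power of
$1+\Delta$. Such a $T$ differs from a classical operator by a compact one,
so it is a matrix over $\maA$. If $Z$ is compact and disjoint from $C$, the
usual parametrix construction \cite{Ho2} inverts $T$ near $Z$ by an
operator of the same kind. Thus $T$ is invertible over $\maA[Z]$.

For an open set $U$, the symbol $K^1(U)$ below denotes the group of
homotopy classes of maps $U\to\GL_\infty(\CC)$, with no support condition.

\begin{theorem}\label{thm.obstruction}
Let $T$ have principal symbol $a$.
\begin{enumerate}
\item If $T$ is invertible over $\maQ[Z]$, then for every compact
$Z'\subset Z\smallsetminus C$ the class $[a]\in K^1(Z')$ extends to $Z$.
\item If $T$ is invertible over $\maQ$, then
$[a]\in K^1(V\smallsetminus C)$ is the restriction of
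$\sigma[T]\in K^1(V)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The class $\sigma[T]\in K^1(Z)$ restricts to $[a]$, by Theorem
\ref{thm.rel} and the invertibility of $T$ over $\maA[Z']$.

(2) Exhaust $V\smallsetminus C$ by an increasing sequence of compact
submanifolds with boundary $Z_j$. Inverses are unique, so $T$ is invertible
over $\varprojlim\maA[Z_j]$. Consider
\[
 K(\varprojlim\maA[Z_j])\to K(\varprojlim\maQ[Z_j])\to
 \holim K(\maQ[Z_j])\xrightarrow{\ \sigma\ }\holim\Ktop(C(Z_j)).
\]
The group $\pi_1$ of the last term is $K^1(V\smallsetminus C)$. The image
of $[T]$ in it is $[a]$, because $\sigma$ extends the principal symbol. In
the second term, the class $[T]$ also comes from $K_1(\maQ)$. So its image
is the restriction of $\sigma[T]$.
\end{proof}

\section{Examples and applications\label{Sec.Ex}}

We begin with the classification of invertible matrices. Call two matrices
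over $\maM$ \emph{stably equivalent} if, after adding identity blocks, they
agree modulo $\Psi^{-\infty}$ up to a product of elementary matrices over
$\maM$. If $T$ is invertible over $\maQ$, its analytic index is the image
of $[T]$ under the boundary map $K_1(\maQ)\to K_0(\Psi^{-\infty})=K^0(B)$.

\begin{theorem}\label{thm.reduction}
Let $T$ and $T'$ be matrices over $\maM$ that are invertible over
$\maQ(M|B)$.
\begin{enumerate}
\item They are stably equivalent if, and only if, $\sigma[T]=\sigma[T']$ in
$K^1(V)$.
\item $T$ is stably equivalent to a classical elliptic family of order
zero.
\item The analytic index of $T$ is the Atiyah--Singer topological index of
$\sigma[T]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Elementary matrices over $\maQ$ lift to $\maM$. So (1) restates the
injectivity of $\sigma$ on $K_1$. Represent $\sigma[T]$ by a smooth map
$V\to\GL_N(\CC)$, and quantize this map to a classical family $A$. Then
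$\sigma[A]=\sigma[T]$, which gives (2). The families $T$ and $A$ have the
same index, so (3) follows from \cite{AS}.
\end{proof}

From now on $B$ is a point. By Proposition \ref{prop.hypo}, the last
theorem applies to every differential or pseudodifferential square system
that is microhypoelliptic together with its adjoint. The group $K_0$
restricts the bundles between which such an operator can act.

\begin{corollary}
Let $T:\CI(M;E_0)\to\CI(M;E_1)$ be microlocal, with $T$ and $T^*$
microhypoelliptic. Then the pull-backs of $E_0$ and $E_1$ to $S^*M$ are
stably isomorphic.
\end{corollary}

\begin{proof}
Write $E_0$ and $E_1$ as the ranges of idempotent matrices over $\CI(M)$.
The operator $T$ and its parametrix make these idempotents equivalent over
$\maQ$. Apply $\sigma$.
\end{proof}

We now determine the possible principal symbols.

\begin{theorem}\label{thm.symbols}
Let $a:S^*M\to M_N(\CC)$ be smooth, and put $C=\{\det a=0\}$ and
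$\theta=|\det a|^2$. The following are equivalent.
\begin{enumerate}
\item The class $[a]\in K^1(S^*M\smallsetminus C)$ extends to $S^*M$.
\item For some $k$ and $l$, the matrix $a\oplus1_k\oplus\theta1_l$ is the
principal symbol of an operator that is microhypoelliptic together with its
adjoint.
\end{enumerate}
If $N=1$, one can take $k=l=0$. In that case, (1) means that $a=ue^h$ on
$S^*M\smallsetminus C$, where $u$ is smooth and nowhere zero on $S^*M$ and
$h$ is smooth on $S^*M\smallsetminus C$.
\end{theorem}

\begin{proof}
The matrix in (2) has characteristic set $C$, and it has the same class as
$a$ on $U=V\smallsetminus C$. So (2) implies (1), by Proposition
\ref{prop.hypo} and Theorem \ref{thm.obstruction}(2).

For the converse, we first show that it is enough to find a smooth family
$q_t$, $t\ge1$, of invertible matrix functions on $V$ that converges
uniformly to the required symbol as $t\to\infty$. Given such a family,
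choose a smooth nondecreasing function $t(\lambda)\to\infty$ with all the
$(\lambda\partial_\lambda)^jt$, $j\ge1$, bounded. Let it increase so slowly
that each $C^j$-norm of $q^{\pm1}$ on $V\times[1,t(\lambda)]$ is
$O(\log\lambda)$. This is possible by a diagonal argument. The symbol
$q(x,\xi)=q_{t(|\xi|)}(x,\xi/|\xi|)$ is bounded, and for large $\xi$
\[
 |\partial_x^\alpha\partial_\xi^\beta q^{\pm1}|
 \le C_{\alpha\beta}|\xi|^{-|\beta|}\log|\xi| .
\]
A quantization $T$ of $q$ satisfies Definition \ref{def.principal}. Both
$q$ and $q^{-1}$ lie in $S^{1/4}_{1,0}$, so their quantizations are inverse
to each other modulo operators of order $-1/2$. Hence $T$ has a two-sided
pseudodifferential parametrix, and $T$ and $T^*$ are microhypoelliptic.

Fix smooth functions $\mu,\nu:[0,\infty)\to[0,1]$. We take $\mu=0$ on
$[0,1]$, $\mu=1$ on $[2,\infty)$, $\nu=0$ on $[0,2]$, and $\nu=1$ on
$[3,\infty)$.

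Let $N=1$. Taking determinants shows that (1) is equivalent to $a=ue^h$,
and we may assume $|u|=1$. Put
\[
 q_t=u\,(|a|^2+t^{-2})^{1/2}\exp\big(i\nu(t|a|)\operatorname{Im}h\big).
\]
This function is smooth and nowhere zero, and $|q_t-a|\le7/t$.

For general $N$, condition (1) gives $k$ and a smooth map
$u:V\to\GL_l(\CC)$, $l=N+k$, such that $a'=u^{-1}(a\oplus1_k)$ is
null-homotopic on $U$. Let $g_r:U\to\GL_l(\CC)$, $0\le r\le1$, be a smooth
homotopy from $-a'^{-1}$ to $1$. Choose a smooth positive function
$\epsilon=\epsilon(t)\to0$ such that $\epsilon^2$ times the supremum of
$\|g_r\|$ over $\{\theta\ge1/t\}\times[0,1]$ tends to zero. On $U$, put
\[
 z_t=\big(\epsilon^2(1-\nu(t\theta))+\theta\nu(t\theta)\big)
 g_{\mu(t\theta)},\qquad y_t=\epsilon^2a'^{-1}+z_t .
\]
The function $y_t$ vanishes where $t\theta\le1$, so it extends smoothly by
zero to $V$. Since $z_t=\theta$ where $t\theta\ge3$, we have
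$y_t\to\theta1_l$ uniformly. Set
\[
 q_t=\begin{pmatrix}u&0\\0&1\end{pmatrix}
 \begin{pmatrix}a'&\epsilon\\ \epsilon&y_t\end{pmatrix}.
\]
The second factor is invertible on $C$, where $y_t=0$. It is invertible on
$U$, where the Schur complement of $a'$ is $z_t$. Finally, $q_t$ converges
uniformly to $a\oplus1_k\oplus\theta1_l$.
\end{proof}

The obstruction is not confined to winding numbers of determinants. Let
$H\subset TM$ be an oriented Euclidean subbundle of rank $2r$, with
$0<2r<\dim M$. Let $S^+\oplus S^-$ be a nonzero Clifford module for $H^*$,
graded by the chirality element.

\begin{corollary}
Let $D:\CI(M;S^+)\to\CI(M;S^-)$ be any classical first order operator whose
principal symbol is Clifford multiplication by $\xi|_H$. Then $D$ has no
two-sided microlocal parametrix near any point of its characteristic set.
In particular, $D$ and $D^*$ are not both microhypoelliptic.
\end{corollary}

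\begin{proof}
Trivialize the bundles near the base of a characteristic point. The
characteristic set $\{\xi|_H=0\}$ has codimension $2r$. Let $Z$ be a small
closed ball around the point, and let $Z'\subset Z$ be a $(2r-1)$-sphere
linking that set. On $Z'$, the symbol represents a nonzero multiple of the
generator of $K^1(Z')$ \cite{ABS}. This class does not extend to $Z$, so
Theorem \ref{thm.obstruction}(1) applies.
\end{proof}

No condition on the brackets of $H$ is needed. For specific horizontal
Dirac operators on Carnot manifolds, the failure of hypoellipticity was
proved by Hasselmann \cite{Ha}.

We end with ordinary hypoellipticity. Call $T\in\maL$ \emph{pseudolocal} if
$\chi T\chi'$ is regularizing for all $\chi,\chi'\in\CI(M)$ with disjoint
supports. Let $\maQ_{ps}$ be the quotient of the algebra of pseudolocal
operators by $\Psi^{-\infty}$. As in Proposition \ref{prop.hypo}, its
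invertible matrices are those $T$ for which $T$ and $T^*$ are hypoelliptic.

\begin{theorem}
We have $E(\maQ_{ps})\simeq M_+\wedge\Sigma E(\maK)$. For $i\le1$, the
algebraic $K$-group $K_i(\maQ_{ps})$ is the topological $K$-homology group
of $M$ in degree $i-1$.
\end{theorem}

\begin{proof}
Repeat Sections \ref{Sec.Alg} and \ref{Sec.WP}, and the proofs of
Proposition \ref{prop.swindle} and Theorem \ref{thm.homology}, with $X=M$
in place of $S^*M$. The operators $A\in\Psi^0$ are replaced by smooth
functions, and the boxes by open balls in charts. The positions in Lemma
\ref{lem.packets}(a) are projected to $M$. In Lemma \ref{lem.packets}(b)
one uses a fixed direction $\theta_i$. This gives the first formula. By
Proposition \ref{prop.neg}, the fiber of
$M_+\wedge\Sigma K(\maK)\to M_+\wedge\Sigma KU$ has no homotopy in degrees
$\le1$, which gives the second assertion.
\end{proof}

\end{document}
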